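\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Characterization of Dirichlet-to-Neumann Maps]{Characterization of Planar Dirichlet-to-Neumann Maps by Inverse Scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By inverse scattering at zero energy, we determine which operators on the circle are Dirichlet-to-Neumann maps of smooth, possibly anisotropic, conductivities in the disc. Apart from the evident conditions on symbol and symmetry, there are two requirements. The kernel must satisfy the determinant inequalities that Ingerman and Morrow found to be necessary, and an associated Fredholm determinant must have asymptotics of Szeg\H{o} type. One further condition singles out isotropic conductivities. We also show that the inequalities alone describe the closure of the set of Dirichlet-to-Neumann maps, but not the set itself. The proof follows a strategy of Music and Perry, in which positivity excludes exceptional points, and uses the characterization of planar resistor networks.
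\end{abstract}
\maketitle

\section{Introduction}

The electrical potential $u$ in the unit disc $\D$, with boundary $\T$, obeys the conductivity equation
\begin{equation}\label{eq:cond}
\nabla\cdot(\sigma\nabla u)=0,\qquad u|_{\T}=f .
\end{equation}
In this paper a \emph{conductivity} $\sigma$ is a $C^\infty$ function on $\overline\D$ whose values are real, symmetric, positive definite matrices. It is \emph{isotropic} if $\sigma=\gamma I$, and then we write $\gamma$ for $\sigma$. The Dirichlet-to-Neumann map is
\[
\Lambda_\sigma f=\nu\cdot\sigma\nabla u\,|_{\T},
\]
where $\nu=x/|x|$.

Calder\'on's problem asks for $\sigma$ given $\Lambda_\sigma$. In the plane, uniqueness and reconstruction are well understood through the work of Sylvester \cite{Syl}, Nachman \cite{Nac}, Astala, P\"aiv\"arinta and Lassas \cite{AP,ALP}, and Nachman, Regev and Tataru \cite{NRT}. See \cite{CW,Fei} for recent results on the Schr\"odinger version. These theorems all begin with an operator that is known to be a Dirichlet-to-Neumann map. The \emph{characterization problem} is to decide which operators have this property. It is one of the basic questions on Calder\'on's problem listed in \cite{Uhl}, and to our knowledge it has remained open.

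The discrete problem has a complete answer. Colin de Verdi\`ere, Gitler and Vertigan \cite{CGV} and Curtis, Ingerman and Morrow \cite{CIM} characterized the response matrices of planar resistor networks by the signs of certain minors. Ingerman and Morrow \cite{IM} proved that the kernel of $\Lambda_\gamma$ satisfies the same inequalities. Converse statements are known in special classes: see Ingerman \cite{Ing} for layered media, and \cite{Sha,HM,BK} for the Laplace--Beltrami equation, which corresponds to $\det\sigma=1$. There are also descriptions of Faddeev scattering data \cite{HN,Nov,LMS,MP}. They do not say when an abstract boundary operator has such data, or when the medium reconstructed from the data reproduces the operator.

Our starting point is the way Music and Perry \cite{MP} solved the Novikov--Veselov equation. In their work, nonnegativity of a Schr\"odinger operator excludes exceptional points. The $\dbar$-problem in the frequency can then be solved with no smallness condition, and a closed one-form of Grinevich and Manakov \cite{GM} shows that the reconstructed potential is real. Here we have no potential to begin with, so the positivity must be placed on the boundary operator.

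\begin{definition}\label{def:pos}
A linear operator $\Lambda$ on $C^\infty(\T)$ is
\begin{itemize}
\item[(i)] \emph{admissible} if it is a real, symmetric, classical pseudodifferential operator of order one with positive principal symbol, and $\Lambda1=0$;
\item[(ii)] \emph{circularly positive} if, in addition, its kernel $K$ satisfies
\begin{equation}\label{eq:minors}
(-1)^n\det\bigl[K(p_i,q_j)\bigr]_{i,j=1}^n\ge0
\end{equation}
whenever $n\geq1$ and $p_1,\dots,p_n,q_n,\dots,q_1$ are distinct points of $\T$ in cyclic order.
\end{itemize}
\end{definition}

We now attach scattering data to a circularly positive $\Lambda$. A \emph{background} for $\Lambda$ is a smooth positive function $\gamma_0$ on $\R^2$, equal to $1$ for $|x|\ge2$, such that $\Lambda-\Lambda_{\gamma_0}$ is smoothing. One can always be read off from the symbol (Lemma \ref{lem:background}). If $\Lambda-|D|$ is smoothing, one may take $\gamma_0=1$. Consider the exterior problem
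\begin{equation}\label{eq:ext}
\nabla\cdot(\gamma_0\nabla u)=0\ \text{ for }|x|>1,\qquad \gamma_0\partial_\nu u=\Lambda u\ \text{ on }\T .
\end{equation}
Let $\cH$ be the Hilbert space of complex harmonic functions in $L^2(\{|x|<4\})$. For $h\in\cH$ there is a unique solution $u_h$ of \eqref{eq:ext} in $1\le|x|<4$ such that $u_h-h$ extends harmonically to $|x|>2$ and vanishes at infinity (Lemma \ref{lem:ext}). The bilinear form
\[
B(h,h')=\int_{|x|=3}\bigl(h'\,\partial_\nu u_h-u_h\,\partial_\nu h'\bigr)\,dl
\]
records the polarization tensors of $\Lambda$. Regard $x$ as a complex number, and for $k\in\C$ set
\[
H_k(x)=-\frac1{2\pi}\re\sum_{n\ge1}\frac{(ikx)^n}{n\cdot n!},\qquad
(\cK_kh)(x)=B\bigl(h,H_k(x-\cdot)\bigr).
\]
Up to a constant, $H_k$ is the regular part of Faddeev's Green's function. The operator $\cK_k$ is trace class on $\cH$, and we define
\[
\tau(k)=\det(I+\cK_k).
\]
When $\gamma_0=1$, this is the determinant of Nachman's boundary integral equation \cite{Nac}, normalized by $\tau(0)=1$. The zeros of $\tau$ are the \emph{exceptional points}. We will show that there are none, so that $\tau>0$ and we may define
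\begin{gather}
h_k=(I+\cK_k)^{-1}e^{ikx},\qquad \psi(\cdot,k)=u_{h_k},\label{eq:psi}\\
t(k)=B\bigl(h_k,e^{i\bar k\bar x}\bigr),\qquad s(k)=\frac{t(k)}{4\pi\bar k}.\label{eq:t}
\end{gather}
Finally, let
\[
M(\rho)=\frac1{2\pi}\int_0^{2\pi}\log\tau(\rho e^{i\vartheta})\,d\vartheta .
\]

\begin{theorem}\label{thm:main}
A linear operator $\Lambda$ on $C^\infty(\T)$ equals $\Lambda_\sigma$ for some conductivity $\sigma$ if and only if
\begin{itemize}
\item[(a)] $\Lambda$ is admissible and circularly positive, and
\item[(b)] for one background, or equivalently for all, there are constants $a,b$ with
\[
M(\rho)=-a\log\rho+b+O(\rho^{-N})\quad\text{as }\rho\to\infty,\ \text{ for every }N .
\]
\end{itemize}
The conductivity can be chosen isotropic if and only if, in addition,
\begin{itemize}
\item[(c)] $e^{-ikx}\psi(x,k)$ is bounded on $\T\times\C$.
\end{itemize}
If $\Lambda=\Lambda_\gamma$, then
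\begin{equation}\label{eq:sumrule}
8\pi a=\int_\D|\nabla\log\gamma|^2+\int_{|x|>1}|\nabla\log\gamma_0|^2 .
\end{equation}
\end{theorem}

Condition (b) involves a single function of one variable. Under (a), this function is automatically nonincreasing and concave in $\log\rho$. The role of (b) is to prevent the medium from degenerating, as the next theorem shows.

\begin{theorem}\label{thm:closure}
An admissible operator is circularly positive if and only if it lies in the closure of $\{\Lambda_\gamma:\gamma\text{ isotropic}\}$, in the topology of pointwise convergence of bilinear forms on $C^\infty(\T)$. There are circularly positive operators which are not of the form $\Lambda_\sigma$.
\end{theorem}

Two obstacles have to be overcome in proving Theorem \ref{thm:main}. The first is to exclude exceptional points without an equation in the interior. We show that \eqref{eq:minors} implies an argument principle on $\T$, which a solution at an exceptional point would violate. Grinevich \cite{Gri} used a count of nodal domains for a related purpose in the case of the heat operator.

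The second obstacle is that $s$ depends on two real variables and is defined for a large class of operators. Nothing says in advance that the conductivity reconstructed from $s$ is constant near infinity, or that it returns $\Lambda$. Here we use positivity again, to show that $k\mapsto\psi(x,k)$ has no zeros and is of exponential type. This forces $\psi(x,\cdot)$ to be the solution of the $\dbar$-problem at some point $\phi(x)$, and $\phi$ turns out to be an isothermal coordinate. For genuine conductivities, the nonvanishing of these solutions and the recovery of $\phi$ from their growth are ideas of \cite{AP,ALP}.

Section \ref{sec:pre} collects the facts we need. In Section \ref{sec:closure} we approximate $\Lambda$ by networks, which gives the argument principle and the first part of Theorem \ref{thm:closure}. Section \ref{sec:exc} excludes exceptional points, and Section \ref{sec:sym} treats the symmetry of the data and the inverse transform. Theorem \ref{thm:main} is proved in Section \ref{sec:solve}, and Section \ref{sec:end} lists some remaining questions. The example that completes Theorem \ref{thm:closure} is in Appendix \ref{app}.

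\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
We write $\langle f,g\rangle=\int_\T fg\,d\theta$, $\star du=u_{x_1}dx_2-u_{x_2}dx_1$, and
\[
e_w(k)=e^{i(kw+\bar k\bar w)},\qquad G_0(x)=-\frac1{2\pi}\log|x| .
\]
The space $C_0$ consists of the continuous functions on $\C$ that vanish at infinity. A function is \emph{flat} if it vanishes to infinite order on $\T$. Diffeomorphisms preserve orientation, and they act on conductivities by
\[
\Theta_*\sigma=\bigl(D\Theta\,\sigma\,D\Theta^{T}/\det D\Theta\bigr)\circ\Theta^{-1}.
\]
This action carries solutions of \eqref{eq:cond} and their flux forms to solutions and their flux forms. We denote by $\cE$ the space of smooth solutions of \eqref{eq:ext} on $\{|x|\ge1\}$.

\subsection{The $\dbar$-problem}
The Cauchy transform $Pf(k)=\frac1\pi\int\frac{f(\zeta)}{k-\zeta}\,dA(\zeta)$ is bounded from $L^1\cap L^3$ to $C_0$, and $\dbar Pf=f$. The following lemma is standard \cite{Vek,Nac,MP}.

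\begin{lemma}\label{lem:dbar}
{\rm(i)} Let $m$ be a bounded continuous solution of $\dbar m=g\overline m$, where $g\in L^1\cap L^3$. If $m$ vanishes at a point or at infinity, then $m\equiv0$.

{\rm(ii)} Let $s$ be smooth, with $(1+|k|)^Ns\in L^1\cap L^3$ for all $N$. For each $w\in\C$ the problem
\begin{equation}\label{eq:dbar}
\dbar_k\mu=e_{-w}\,s\,\overline\mu,\qquad \mu(w,\cdot)-1\in C_0
\end{equation}
has a unique solution, which depends continuously on $s$. There is a smooth function $\mu_1(w)$ such that $\mu-1$ and $k(\mu-1)-\mu_1$ are smooth $C_0$-valued functions of $w$.
\end{lemma}

\begin{proof}
(i) The function $m\exp(-P(g\overline m/m))$, with the quotient set to zero where $m=0$, is bounded and entire. It is therefore constant.

(ii) The real-linear operator $T_wm=P(e_{-w}s\overline m)$ is compact on $C_0$ and smooth in $w$. By (i) and the Fredholm alternative, $I-T_w$ is invertible. Take $\mu=1+(I-T_w)^{-1}T_w1$. The last assertion follows from $kPf=\frac1\pi\int f+P(\zeta f)$.
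\end{proof}

\subsection{Properties of Dirichlet-to-Neumann maps}
We recall the following results without proof.

\begin{lemma}\label{lem:known}
\begin{itemize}
\item[(i)] \cite{SU,LU} The operator $\Lambda_\sigma$ is admissible. A flat change of $\sigma$ changes it by a smoothing operator.
\item[(ii)] \cite{SU,LU} Suppose that $\gamma_1-\gamma_2=g(\theta)(1-|x|)^j+O((1-|x|)^{j+1})$. Then $\Lambda_{\gamma_1}-\Lambda_{\gamma_2}$ has order $1-j$ and principal symbol $c_jg(\theta)|\xi|^{1-j}$, where $c_j>0$.
\item[(iii)] \cite{Syl} For each $\sigma$ there is a diffeomorphism $\Theta$ of $\overline\D$ with $\Theta_*\sigma$ isotropic. For a smooth conductivity on $\R^2$ equal to $I$ near infinity, the same is achieved by a diffeomorphism $\Phi$ of $\R^2$ which near infinity is holomorphic and equal to $x+O(1/x)$.
\item[(iv)] \cite{IM} For isotropic $\gamma$, the kernel of $\Lambda_\gamma$ satisfies \eqref{eq:minors}.
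\end{itemize}
\end{lemma}

A diffeomorphism of $\T$ preserves cyclic order and multiplies $K(p,q)$ by positive factors depending on $p$ and $q$ separately. By (iii) and (iv), every $\Lambda_\sigma$ is therefore circularly positive.

A \emph{circular planar network} is a finite graph embedded in $\overline\D$, with positive conductances $c_e$ on its edges, which meets $\T$ exactly at its boundary nodes. Its response matrix sends potentials at these nodes to the currents entering there. The quadratic form of this matrix is the minimum of $\sum_ec_e(\mathsf U(e^+)-\mathsf U(e^-))^2$ over vertex functions $\mathsf U$ with the given boundary values.

\begin{theorem}[\cite{CIM}; see also \cite{CGV}]\label{thm:CIM}
Let $R$ be a real symmetric matrix with zero row sums, indexed by finitely many points of $\T$. If $R$ satisfies \eqref{eq:minors} in place of $K$, then it is the response matrix of a circular planar network with these boundary nodes.
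\end{theorem}

\begin{lemma}\label{lem:background}
Every admissible $\Lambda$ has a background. If $\Lambda=\Lambda_\sigma$ and $\gamma_0$ is any background, there is a smooth conductivity $\tilde\sigma$ on $\R^2$ which equals $\gamma_0$ outside $\D$ and satisfies $\Lambda_{\tilde\sigma}=\Lambda$. For isotropic $\sigma$ one may take $\tilde\sigma=\sigma$ in $\D$.
\end{lemma}

\begin{proof}
The principal symbol of a real symmetric operator of order $1-j$ is real and even, so it has the form $g(\theta)|\xi|^{1-j}$. By Lemma \ref{lem:known}(ii) we can choose the normal derivatives of $\gamma_0$ on $\T$ one at a time so as to match the symbol of $\Lambda$. Borel's lemma then gives $\gamma_0$.

If $\sigma$ is isotropic, Lemma \ref{lem:known}(ii) shows that $\sigma-\gamma_0$ is flat. In general, take $\Theta$ from Lemma \ref{lem:known}(iii). Continue an almost analytic extension of $\Theta|_\T$ from a thin collar to a diffeomorphism $\Theta_1$ of $\overline\D$, so that $\dbar\Theta_1$ is flat. Since $\Theta_1^{-1}\circ\Theta$ fixes $\T$, the conductivity $\tilde\sigma=(\Theta_1^{-1}\circ\Theta)_*\sigma$ has Dirichlet-to-Neumann map $\Lambda$. It is isotropic up to a flat term, so $\tilde\sigma-\gamma_0I$ is flat by Lemma \ref{lem:known}(i) and (ii).
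\end{proof}

The kernel of an admissible operator obeys $|K(p,q)|\le C|p-q|^{-2}$, and
\begin{equation}\label{eq:form}
\langle\Lambda f,g\rangle=-\frac12\iint K(p,q)\,(f(p)-f(q))\,(g(p)-g(q))\,d\theta_p\,d\theta_q .
\end{equation}
Indeed, symmetry and $\Lambda1=0$ give \eqref{eq:form} as a distributional pairing. Multiplying the Schwartz kernel by a function that vanishes to second order on the diagonal gives the kernel of an operator of order $-1$, which is integrable. In particular, \eqref{eq:minors} with $n=1$ implies $\Lambda\ge0$.

\subsection{The exterior problem}

\begin{lemma}\label{lem:ext}
Let $\Lambda\ge0$ be admissible. For each $h\in\cH$ the solution $u_h$ exists and is unique. The map $h\mapsto u_h|_\T$ is continuous from $\cH$ to $C^\infty(\T)$ and has dense range. The form $B$ is bounded, real and symmetric, $B(1,\cdot)=0$, and
\begin{equation}\label{eq:green}
(u_h-h)(x)=-B\bigl(h,G_0(x-\cdot)\bigr)\qquad\text{for }|x|>4 .
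\end{equation}
\end{lemma}

\begin{proof}
The inversion $x\mapsto1/\bar x$ turns the exterior Dirichlet problem for bounded functions into an interior problem with a smooth conductivity. Let $w_g$ be the bounded exterior solution with boundary value $g$, and put $\Lambda_eg=-\gamma_0\partial_\nu w_g$. Then $\Lambda+\Lambda_e$ is elliptic and symmetric, and its null space consists of the constants.

Take a cutoff $\chi$ equal to $0$ for $|x|\le2$ and to $1$ for $|x|\ge3$. Correcting $\chi h$ by a bounded function, we obtain a solution $w^h$ of the differential equation which vanishes on $\T$ and for which $w^h-h$ extends to a bounded harmonic function in $|x|>2$. Its total flux is zero. The function $w^h+w_g$ satisfies the boundary condition in \eqref{eq:ext} exactly when
\[
(\Lambda+\Lambda_e)g=\gamma_0\partial_\nu w^h .
\]
This determines $g$ up to a constant, which the condition at infinity fixes. Continuity follows from elliptic regularity.

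Write $[u,v]=\int_{|x|=3}(v\partial_\nu u-u\partial_\nu v)\,dl$. This bracket vanishes when both functions are harmonic in the disc $|x|<4$, and also when both are bounded and harmonic in $|x|>2$. By the symmetry of $\Lambda$ we have $[u_h,u_{h'}]=0$. Expanding this identity gives $B(h,h')=B(h',h)$. Since $u_1=1$, we have $B(1,\cdot)=0$. Equation \eqref{eq:green} is Green's representation formula for $u_h-h$.

Suppose that a distribution $\ell$ on $\T$ annihilates every $u_h$. Then $\ell(1)=0$, so $\ell=(\Lambda+\Lambda_e)g$ for a distribution $g$, and
\[
0=\ell(u_h)=\langle g,\gamma_0\partial_\nu w^h\rangle=[w^h,w_g]=[h,w_g].
\]
Taking $h=x^n$ and $h=\bar x^n$, we find that $w_g$ is constant near infinity. By unique continuation $g$ is constant, so $\ell=0$.
\end{proof}

The operator $\cK_k$ maps $\cH$ into entire harmonic functions, and boundedly into those on any larger disc. Hence it is trace class and smooth in $k$ in the trace norm. It commutes with complex conjugation, so $\tau$ is real.

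\section{Closure of the set of Dirichlet-to-Neumann maps}\label{sec:closure}

Let $\Lambda$ be circularly positive, and put $p_j=e^{2\pi ij/N}$ for $1\le j\le N$. Define
\[
R_{ij}=(2\pi/N)^2K(p_i,p_j)\qquad(i\ne j),
\]
and choose the diagonal entries so that the row sums vanish. The minors in \eqref{eq:minors} involve no diagonal entries. By Theorem \ref{thm:CIM}, $R$ is the response matrix of a network $\Gamma_N$.

Our first use of $\Gamma_N$ is an argument principle. Its discrete form goes back to the rectangle tilings of \cite{BSST}.

\begin{proposition}\label{prop:wind}
Let $u,v\in C^\infty(\T)$ be real, with $\partial_\theta v=\Lambda u$. Then the curve $u+iv$ has nonnegative winding number about every point not on it.
\end{proposition}

\begin{proof}
Put $u_j=u(p_j)$, $v_0=v(1)$ and $v_j=v_{j-1}+(Ru)_j$. Then
\[
v_j-v_0=\sum_{i\le j<l}R_{il}(u_l-u_i).
\]
If $I$ is the arc from $1$ to $p_j$, this is a Riemann sum for
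\[
\int_I\int_{\T\setminus I}K(p,q)(u(q)-u(p))\,d\theta_q\,d\theta_p=v(p_j)-v(1).
\]
The last equality is \eqref{eq:form} with $g$ tending to the indicator of $I$. The integrand is $O(|p-q|^{-1})$, so pairs with $|p-q|<\delta$ contribute $O(\delta)$ to both the sum and the integral, uniformly in $j$ and $N$. Hence the closed polygon with successive vertices $u_j+iv_{j-1}$, $u_j+iv_j$ converges uniformly to $u+iv$ as $N\to\infty$.

Let $\mathsf U$ be the potential on $\Gamma_N$ with boundary values $u_j$. The current is divergence free at interior vertices, so it has a stream function $\mathsf V$ on the faces. For each oriented edge $e$, with faces $e^l$ and $e^r$ on its left and right,
\[
\mathsf V(e^l)-\mathsf V(e^r)=c_e\bigl(\mathsf U(e^+)-\mathsf U(e^-)\bigr).
\]
We normalize $\mathsf V$ to equal $v_j$ on the face adjoining the arc from $p_j$ to $p_{j+1}$. Let $\chi_a$ be the indicator of $(a,\infty)$. The flow $\chi_b(\mathsf V(e^l))-\chi_b(\mathsf V(e^r))$ is also divergence free at interior vertices, and summation by parts gives
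\begin{multline*}
\sum_j\chi_a(u_j)\bigl(\chi_b(v_j)-\chi_b(v_{j-1})\bigr)\\
=\sum_e\bigl(\chi_a(\mathsf U(e^+))-\chi_a(\mathsf U(e^-))\bigr)\bigl(\chi_b(\mathsf V(e^l))-\chi_b(\mathsf V(e^r))\bigr).
\end{multline*}
Each term on the right is nonnegative. For generic $a,b$, the left side counts the signed crossings of the polygon with the horizontal ray to the right of $a+ib$. It is thus the winding number about that point. Now let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{thm:closure}]
Let $f_i,g_j\ge0$ be supported in disjoint arcs ordered like the points in \eqref{eq:minors}. By multilinearity and Lemma \ref{lem:known}(iv),
\[
(-1)^n\det\bigl[\langle\Lambda_\gamma f_i,g_j\rangle\bigr]\ge0 .
\]
This passes to the closure, and shrinking the arcs gives \eqref{eq:minors}.

Conversely, let $\Lambda$ be circularly positive. For real $f\in C^\infty(\T)$, \eqref{eq:form} shows that $E_N(f)=\sum R_{ij}f(p_i)f(p_j)$ tends to $\langle\Lambda f,f\rangle$. By polarization, it suffices to fix $N$ and find $\gamma_\eps$ with $\langle\Lambda_{\gamma_\eps}f,f\rangle\to E_N(f)$ for all such $f$.

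Draw $\Gamma_N$ with polygonal edges, and subdivide them into conductors in series so that each edge $e$ is a segment, of length $|e|$. Attach a radial unit segment outside $\D$ to each boundary node. Let $\omega$ be arc length measure on this graph, with weight $c_e|e|$ on $e$ and weight $1$ on the outer segments. With a standard mollifier $\eta_\eps$, set
\[
\gamma_\eps=\eps+\eta_\eps*\omega .
\]

Let $\mathsf U$ be the network potential of $f$. On a thin rhombus with long diagonal $e$, let $U_0$ be the affine function that interpolates $\mathsf U$ and has gradient parallel to $e$. Put $U_0=f$ on $\T$. These pieces meet only at vertices, at positive angles, so $U_0$ extends to a Lipschitz function on $\overline\D$. Its gradient is continuous at $\omega$-almost every point of $\overline\D$. Therefore
\[
\langle\Lambda_{\gamma_\eps}f,f\rangle\le\int_\D\gamma_\eps|\nabla U_0|^2\longrightarrow\int_\D|\nabla U_0|^2\,d\omega=E_N(f).
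\]

For the lower bound, let $J=\xi\,\omega$ be the network current. Here $\xi=\nabla U_0$ on the edges, and $\xi$ is continued along the outer segments so that $\operatorname{div}J=0$ in $|x|<2$. Put $J_\eps=\eta_\eps*J$. By the Cauchy--Schwarz inequality, $|J_\eps|^2\le\gamma_\eps\cdot\eta_\eps*(|\xi|^2\omega)$. If $U_\eps$ solves \eqref{eq:cond} for $\gamma_\eps$, then $\int_\D J_\eps\cdot\nabla(U_\eps-U_0)=0$, and so
\[
\int_\D\gamma_\eps|\nabla U_\eps|^2\ge2\int_\D J_\eps\cdot\nabla U_0-\int_\D\frac{|J_\eps|^2}{\gamma_\eps}\ge E_N(f)-o(1).\qedhere
\]
\end{proof}

\section{Absence of exceptional points}\label{sec:exc}

From now on $\Lambda$ is circularly positive and $\gamma_0$ is fixed. If $u\in\cE$ is real, then $\gamma_0\star du$ is closed, and its period is $\langle\Lambda u,1\rangle=0$. Choose a primitive $v$ and put $f=u+iv$. This function is holomorphic for $|x|>2$, its Jacobian is $\gamma_0|\nabla u|^2$, and $\partial_\theta v=\Lambda u$ on $\T$. Let $n_\rho(c)$ be the winding number of $f$ on $|x|=\rho$ about $c$.

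\begin{lemma}\label{lem:arg}
Let $u$ be nonconstant, $\rho>1$, and $c\notin f(\{|x|=\rho\})$. Then $n_\rho(c)\ge0$. If $f(x_0)=c$ for some $1\le|x_0|<\rho$, then $n_\rho(c)\ge1$.
\end{lemma}

\begin{proof}
By Sard's theorem, almost every $c'$ is a regular value of $f$ lying on neither boundary curve. For such $c'$, the difference $n_\rho(c')-n_1(c')$ is the number of preimages of $c'$ in the annulus, and $n_1(c')\ge0$ by Proposition \ref{prop:wind}. By unique continuation $\nabla u\ne0$ on a dense set, so the image of each neighborhood of $x_0$ has interior points. Since $n_\rho$ is constant near $c$, both claims follow.
\end{proof}

Let $k\neq0$. We say that a function has \emph{type} $(k,c)$ if near infinity it equals
\begin{equation}\label{eq:type}
e^{ikx}\bigl(c+A_1(x)\bigr)+\overline{e^{ikx}A_2(x)},
\end{equation}
where $A_1,A_2$ are holomorphic and vanish at infinity.

\begin{lemma}\label{lem:unique}
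The only element of $\cE$ of type $(k,0)$ is zero.
\end{lemma}

\begin{proof}
The real and imaginary parts of such an element have the form $\re(e^{ikx}A)$ near infinity, with $A$ holomorphic and $A(\infty)=0$. If $A\not\equiv0$, then $e^{ikx}A$ has negative winding number about $0$ on large circles, contrary to Lemma \ref{lem:arg}. Thus $A\equiv0$, and unique continuation finishes the proof.
\end{proof}

\begin{proposition}\label{prop:psi}
We have $\tau>0$ on $\C$. For $k\ne0$, $\psi(\cdot,k)$ is the unique element of $\cE$ of type $(k,1)$, and its coefficients satisfy
\begin{equation}\label{eq:coef}
A_1=\frac{B(h_k,e^{-ikx})}{4\pi ik}\,\frac1x+O(x^{-2}),\qquad A_2=\frac{\overline{s(k)}}{ix}+O(x^{-2}).
\end{equation}
\end{proposition}

\begin{proof}
For $|y|<|x|$ let
\[
j_x(y)=\int_0^y\frac{e^{-ik\zeta}}{x-\zeta}\,d\zeta=\frac{1-e^{-iky}}{ikx}+O(x^{-2}).
\]
Differentiating in $y$, we see that
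\begin{equation}\label{eq:faddeev}
(G_0+H_k)(x-y)=(G_0+H_k)(x)+\frac1{2\pi}\re\bigl(e^{ikx}j_x(y)\bigr).
\end{equation}
Suppose that $(I+\cK_k)h=ce^{ikx}$. Then $h$ is entire, so $u_h\in\cE$. By \eqref{eq:green}, for $|x|>4$,
\[
u_h(x)=ce^{ikx}-B\bigl(h,(G_0+H_k)(x-\cdot)\bigr).
\]
Since $B$ annihilates constants, \eqref{eq:type} holds in $|x|>4$ with
\[
A_1(x)=-\frac1{4\pi}B(h,j_x),\qquad A_2(x)=-\frac1{4\pi}B(\overline h,j_x).
\]
If $c=0$, Lemma \ref{lem:unique} gives $u_h=0$. Then $h$ vanishes at infinity, so $h=0$. Thus $\tau$ has no zeros, and it is positive because $\tau(0)=1$. The case $c=1$ gives \eqref{eq:coef}, and uniqueness follows from Lemma \ref{lem:unique}.
\end{proof}

Note that $\psi$ is smooth in $(x,k)$ and that $\psi(x,0)=1$. The function $s$ is smooth, also at $k=0$, because $e^{i\bar k\bar x}$ may be replaced by $e^{i\bar k\bar x}-1$ in \eqref{eq:t}. The next result is our second use of positivity.

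\begin{proposition}\label{prop:growth}
For all $k\in\C$ and $|x|\ge1$ we have $\psi(x,k)\ne0$ and $|s(k)|\le4$. Moreover,
\begin{equation}\label{eq:growth}
|\psi(x,k)|\le
\begin{cases}
|e^{ikx}|\,e^{50|k|/|x|},&|x|\ge10,\\
e^{15|k|},&1\le|x|\le10 .
\end{cases}
\end{equation}
\end{proposition}

\begin{proof}
We may assume $k\ne0$. For $\lambda\in\C$, the real solution $\re(\lambda\psi)$ has a conjugate function for which $f=f_\lambda$ is given in $|x|>4$ by
\[
f_\lambda=e^{ikx}\bigl(\lambda(1+A_1)+\overline\lambda A_2\bigr).
\]
If $\lambda\ne0$, then $f_\lambda$ has winding number zero about $0$ on large circles. By Lemma \ref{lem:arg} it has no zeros in $|x|\ge1$. For fixed $x$, the real-linear map $\lambda\mapsto f_\lambda(x)$ is therefore onto $\C$. Its real part $\re(\lambda\psi(x,k))$ cannot vanish identically, so $\psi(x,k)\ne0$.

It also follows that $|A_2|\neq|1+A_1|$ in $|x|>4$, and hence that $|A_2|<|1+A_1|$ there. The Schwarz lemma and \eqref{eq:coef} give $|s(k)|\le4$.

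Now let $|\lambda|=1$, and write $f_\lambda=\lambda\exp(ikx+\sum_{n\ge1}c_nx^{-n})$ in $|x|>4$. The winding number $n_5(c)$ is nonnegative and vanishes for $c$ near $0$. Stokes' theorem for the form $\log|c|\,d\arg c$ gives
\[
0\le\int_\C\frac{n_5(c)}{|c|^2}\,dA(c)=\int_{|x|=5}\log|f_\lambda|\,d\arg f_\lambda
=\pi\Bigl(25|k|^2-\sum_{n\ge1}n|c_n|^2\,5^{-2n}\Bigr).
\]
Hence $|c_n|\le5^{n+1}|k|$, and $|f_\lambda|\le|e^{ikx}|e^{50|k|/|x|}$ for $|x|\ge10$. By Lemma \ref{lem:arg}, the values of $|f_\lambda|$ in $1\le|x|\le10$ do not exceed its maximum on $|x|=10$. Since $|\psi|\le\max_{|\lambda|=1}|f_\lambda|$, we obtain \eqref{eq:growth}.
\end{proof}

\section{Symmetry of the scattering data}\label{sec:sym}

We first check that the data of $\Lambda$ obey the identities familiar for real potentials. Compare \cite{Nac} and \cite[Lemma 5.1]{MP}, and see \cite{HN} for derivatives of the determinant.

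\begin{lemma}\label{lem:ident}
We have
\[
\dbar_k\psi=s\,\overline\psi,\qquad t(k)=\overline{t(-k)},
\]
and
\begin{equation}\label{eq:tau}
\partial_k\log\tau=-\frac{B(h_k,e^{-ikx})}{4\pi k},\qquad \dbar_k\partial_k\log\tau=-|s|^2 .
\end{equation}
The functions $\psi(\cdot,k)$ and $\overline{\psi(\cdot,k)}$, $k\in\C$, span a dense subspace of $C^\infty(\T)$.
\end{lemma}

\begin{proof}
Since $\partial_kH_k=-(e^{ikx}-1)/(4\pi k)$, the derivatives of $\cK_k$ have rank at most one:
\[
(\partial_k\cK_k)h=-\frac{B(h,e^{-ikx})}{4\pi k}\,e^{ikx},\qquad
(\dbar_k\cK_k)h=-\frac{B(h,e^{i\bar k\bar x})}{4\pi\bar k}\,\overline{e^{ikx}} .
\]
Differentiating \eqref{eq:psi} gives $\dbar_kh_k=s\,\overline{h_k}$, and hence the equation for $\psi$. The first formula in \eqref{eq:tau} is the trace of $(I+\cK_k)^{-1}\partial_k\cK_k$. The second follows from it, because $B(\overline{h_k},e^{-ikx})=4\pi k\,\overline{s(k)}$.

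The symmetry of $B$ and the identity $H_k(-x)=H_{-k}(x)$ give $B(\cK_kh,h')=B(h,\cK_{-k}h')$. Therefore
\[
t(k)=B\bigl(e^{ikx},(I+\cK_{-k})^{-1}\overline{e^{-ikx}}\bigr)=B\bigl(e^{ikx},\overline{h_{-k}}\bigr)=\overline{t(-k)} .
\]

Finally, let $\ell\in\cH^*$ annihilate all $h_k$ and $\overline{h_k}$. The $k$-derivatives of $(I+\cK_k)^{-1}$ have range in the span of $h_k$ and $\overline{h_k}$. Thus $\ell\circ(I+\cK_k)^{-1}$ is independent of $k$ and equals $\ell$. It follows that $\ell$ annihilates all $e^{ikx}$ and their conjugates, so $\ell=0$. Now apply Lemma \ref{lem:ext}.
\end{proof}

The next proposition is the smooth case of \cite[Lemma 5.2 and Proposition 5.4]{MP}, restated for conductivities. We include a proof, based like theirs on the one-form of Grinevich and Manakov \cite{GM}.

\begin{proposition}\label{prop:inverse}
Let $s$ be as in Lemma \ref{lem:dbar}(ii), and suppose that $t=4\pi\bar ks$ satisfies $t(k)=\overline{t(-k)}$. Then $\mu(w,0)>0$. With
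\[
\gamma(w)=\mu(w,0)^2,\qquad U(w,k)=e^{ikw}\,\frac{\mu(w,k)}{\mu(w,0)},
\]
we have $\nabla\cdot(\gamma\nabla U(\cdot,k))=0$ in $\R^2$ for every $k$.
\end{proposition}

\begin{proof}
Let $\Psi_1$ and $\Psi_2$ solve $\dbar_k\Psi=s\overline\Psi$. By the symmetry of $t$,
\[
\dbar_k\,\frac{\Psi_1(k)\Psi_2(-k)}{k}=\frac{\re\bigl(t(k)\overline{\Psi_1(k)}\Psi_2(-k)\bigr)}{2\pi|k|^2},
\]
which is real. Hence the form $\re\bigl(\Psi_1(k)\Psi_2(-k)\,dk/k\bigr)$ is closed on $\C\setminus\{0\}$. Comparing its integrals over large and small circles, we get
\begin{equation}\label{eq:GM}
\im\frac1{2\pi}\int_0^{2\pi}\Psi_1(\rho e^{i\vartheta})\Psi_2(-\rho e^{i\vartheta})\,d\vartheta=\im\bigl(\Psi_1(0)\Psi_2(0)\bigr).
\end{equation}

Put $\Psi=e^{ikw}\mu$. Taking $\Psi_1=\Psi_2=\Psi$ and letting $\rho\to\infty$ shows that $\mu(w,0)^2$ is real. It is nonzero by Lemma \ref{lem:dbar}(i). The same holds for the data $\lambda s$ with $0\le\lambda\le1$, and $\mu=1$ when $\lambda=0$. By continuity in $\lambda$, $\mu(w,0)>0$.

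The function $\Delta_w\Psi$ also solves the $\dbar_k$-equation, and as $k\to\infty$,
\[
e^{-ikw}\Delta_w\Psi=4(\partial_w+ik)\dbar_w\mu\longrightarrow Q(w):=4i\,\dbar_w\mu_1(w).
\]
Applying \eqref{eq:GM} to $\Delta_w\Psi$ and $\Psi$ shows that $Q$ is real. Then $e^{-ikw}(\Delta_w\Psi-Q\Psi)$ solves the equation in \eqref{eq:dbar} and vanishes at infinity, so it is zero. Thus $\Delta_w\Psi=Q\Psi$ for every $k$, including $k=0$. The claim follows from
\[
\nabla\cdot(\gamma\nabla U)=\mu(\cdot,0)\,\Delta\Psi-\Psi\,\Delta\mu(\cdot,0).\qedhere
\]
\end{proof}

\section{Solving the characterization problem}\label{sec:solve}

We begin by expressing condition (b) in terms of $s$.

\begin{lemma}\label{lem:szego}
Condition {\rm(b)} holds for $\gamma_0$ if and only if $(1+|k|)^Ns\in L^2$ for all $N$. In that case $s$ satisfies the hypotheses of Proposition \ref{prop:inverse}, and $a=-\lim_{\rho\to\infty}\rho M'(\rho)$.
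\end{lemma}

\begin{proof}
By \eqref{eq:tau}, $-\rho M'(\rho)$ equals the nondecreasing function
\[
I(\rho)=\frac2\pi\int_{|k|<\rho}|s|^2\,dA .
\]
If $I$ converges faster than any power of $1/\rho$, integration gives (b). Conversely, (b) implies
\[
I(\rho)\le\frac{M(\rho)-M(2\rho)}{\log2}=a+O(\rho^{-N}),\qquad a+O(\rho^{-N})\le I(2\rho),
\]
so that $I(\rho)=a+O(\rho^{-N})$ for every $N$. The weighted $L^1$ and $L^3$ bounds follow from the Cauchy--Schwarz inequality and $|s|\le4$. The symmetry is in Lemma \ref{lem:ident}.
\end{proof}

\begin{proposition}\label{prop:nec}
If $\Lambda=\Lambda_\sigma$, then {\rm(b)} holds for every background. If $\sigma$ is isotropic, then {\rm(c)} and \eqref{eq:sumrule} hold as well.
\end{proposition}

\begin{proof}
Take $\tilde\sigma$ from Lemma \ref{lem:background} and $\Phi$ from Lemma \ref{lem:known}(iii). Then $\Phi_*\tilde\sigma=\tilde\gamma$ is isotropic, and $Q=\tilde\gamma^{-1/2}\Delta\tilde\gamma^{1/2}\in C_c^\infty$.

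We use the standard construction of Faddeev solutions \cite{Nac,LMS}. Let $G_k$ be Faddeev's Green's function, which differs from $G_0+H_k$ by a constant. For large $|k|$, a Neumann series solves
\[
\Psi=e^{ikw}-G_k*(Q\Psi),
\]
and $\tilde\mu=e^{-ikw}\Psi$ tends to $1$ uniformly with all its derivatives as $k\to\infty$. Integration by parts shows that $\tilde t(k)=\int e_w(k)\,Q\,\tilde\mu\,dA(w)$ is $O(|k|^{-N})$ for every $N$.

The function $\tilde\gamma^{-1/2}\Psi$ solves the conductivity equation for $\tilde\gamma$ in the whole plane. Its flux through large circles therefore vanishes, which means that $\int Q\Psi=0$. By \eqref{eq:faddeev}, $\Psi$ has type $(k,1)$, and its coefficients are given by \eqref{eq:coef} with the functional $\int Q\Psi\,(\cdot)$ in place of $B(h_k,\cdot)$.

The restriction of $(\tilde\gamma^{-1/2}\Psi)\circ\Phi$ to $|x|\ge1$ belongs to $\cE$. Since $\Phi=x+O(1/x)$, it has type $(k,1)$, with the same leading coefficient of $A_2$ as $\Psi$. By Proposition \ref{prop:psi} it equals $\psi(\cdot,k)$, and $t(k)=\tilde t(k)$ for large $|k|$. Lemma \ref{lem:szego} now gives (b).

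If $\sigma$ is isotropic, we take $\Phi$ to be the identity. Then $e^{-ikx}\psi=\gamma_0^{-1/2}\tilde\mu$ for large $|k|$, which gives (c). Comparing the leading coefficients of $A_1$ and using \eqref{eq:tau}, we also find
\[
k\,\partial_k\log\tau=-\frac1{4\pi}\int Q\tilde\mu\longrightarrow-\frac1{4\pi}\int Q=-\frac1{16\pi}\int|\nabla\log\tilde\gamma|^2 .
\]
Since $\rho M'(\rho)$ is the circular mean of $2\re(k\,\partial_k\log\tau)$, this proves \eqref{eq:sumrule}.
\end{proof}

We turn to sufficiency. Assume (a) and (b), and let $\mu$, $\gamma$ and $U$ be obtained from $s$ by Proposition \ref{prop:inverse}.

\begin{proposition}\label{prop:phi}
There is a smooth function $\phi$ on $\{|x|\ge1\}$ such that
\begin{equation}\label{eq:match}
\psi(x,k)=U(\phi(x),k)\qquad\text{for all }k\in\C .
\end{equation}
It is holomorphic in $|x|>1$, it satisfies $\phi(x)=x+O(1/x)$, and $\gamma\circ\phi$ is a constant multiple of $\gamma_0$. With the branch of the logarithm that vanishes at $k=0$,
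\begin{equation}\label{eq:phi}
\sup_{x,k}\,\bigl|\log\psi(x,k)-ik\phi(x)\bigr|<\infty .
\end{equation}
\end{proposition}

\begin{proof}
Fix $x$. By Proposition \ref{prop:growth}, $\log\psi(x,\cdot)$ is defined on all of $\C$. The function $\beta=P(s\overline\psi/\psi)$ is bounded uniformly in $x$ and $k$, and $\log\psi-\beta$ is entire in $k$ by Lemma \ref{lem:ident}. By \eqref{eq:growth} its real part is at most $C_x(1+|k|)$, so it is affine. We conclude that
\[
\log\psi(x,k)=ik\phi(x)+\beta(k)-\beta(0)
\]
for some number $\phi(x)$. This is \eqref{eq:phi}. It shows that $\phi$ is the uniform limit of $(ik)^{-1}\log\psi(\cdot,k)$, and so is continuous. Letting $k\to\infty$ in all directions in \eqref{eq:growth} gives $|\phi(x)-x|\le50/|x|$ for $|x|\ge10$.

The function $m=e^{-ik\phi(x)}\psi(x,k)$ is a bounded solution of the equation in \eqref{eq:dbar} with $w=\phi(x)$, and it equals $1$ at $k=0$. Because $\mu(w,0)$ is real, the same is true of $\mu(w,\cdot)/\mu(w,0)$. Lemma \ref{lem:dbar}(i) shows that the two agree, which is \eqref{eq:match}.

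At any point $w$, Lemma \ref{lem:dbar}(ii) gives $|\partial_wU|>|\dbar_wU|$ for large $|k|$. Thus $U(\cdot,k)$ is a diffeomorphism near $w$. Inverting it in \eqref{eq:match} shows that $\phi$ is smooth up to $\T$.

As $k\to\infty$, the amplitude $m(x,k)$ tends to $m_\infty=(\gamma\circ\phi)^{-1/2}$, together with its $x$-derivatives. Substituting $\psi=e^{ik\phi}m$ into \eqref{eq:ext} gives
\[
-k^2\gamma_0m\,\nabla\phi\cdot\nabla\phi
+ik\bigl(2\gamma_0\nabla\phi\cdot\nabla m+m\,\nabla\cdot(\gamma_0\nabla\phi)\bigr)
+\nabla\cdot(\gamma_0\nabla m)=0 .
\]
Dividing first by $k^2$ and then by $k$, we obtain
\[
\partial\phi\,\dbar\phi=0,\qquad \nabla\cdot\bigl(\gamma_0m_\infty^2\nabla\phi\bigr)=0 .
\]
By the first equation, the continuous function $\partial\phi$ is holomorphic wherever it is nonzero. By Rad\'o's theorem it is holomorphic in $|x|>1$. It is not identically zero, since $\phi-x$ vanishes at infinity. Its zeros are therefore isolated, and $\dbar\phi=0$. The second equation now reads $\dbar(\gamma_0m_\infty^2)\,\partial\phi=0$, so the real function $\gamma_0m_\infty^2$ is constant.
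\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The necessity of (a) was noted after Lemma \ref{lem:known}. The necessity of (b) and (c), and formula \eqref{eq:sumrule}, are Proposition \ref{prop:nec}.

Conversely, assume (a), and assume (b) for one background. Multiply $\gamma$ by a constant so that $\gamma\circ\phi=\gamma_0$. By \eqref{eq:match} and the density statement in Lemma \ref{lem:ident}, functions of the form $F\circ\phi$, with $F$ smooth, are dense in $C^\infty(\T)$. They separate points and tangent vectors, so $\phi|_\T$ is an embedding. Let $\Omega$ be the smooth domain bounded by $\phi(\T)$.

Let $V$ be a real linear combination of the real and imaginary parts of the functions $U(\cdot,k)$. Then $V\circ\phi\in\cE$. Since $\phi$ is holomorphic, on $\T$ we have
\begin{equation}\label{eq:flux}
\Lambda(V\circ\phi)\,d\theta=\gamma_0\star d(V\circ\phi)=\phi^*(\gamma\star dV).
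\end{equation}
By Stokes' theorem,
\[
\langle\Lambda(V\circ\phi),V\circ\phi\rangle=\pm\int_\Omega\gamma|\nabla V|^2,
\]
where the sign is the orientation of $\phi|_\T$. As $\Lambda\ge0$ and $V$ can be nonconstant on $\Omega$, the orientation is positive.

We can therefore extend $\phi|_\T$ to a diffeomorphism $\Theta:\overline\D\to\overline\Omega$. Put $\sigma=(\Theta^{-1})_*\gamma$. Then $V\circ\Theta$ solves \eqref{eq:cond} with boundary value $V\circ\phi$, and its flux form on $\T$ is the right side of \eqref{eq:flux}. Hence $\Lambda_\sigma=\Lambda$ on a dense subspace of the real functions in $C^\infty(\T)$, and so everywhere.

If (c) also holds, \eqref{eq:phi} shows that $e^{ik(\phi(x)-x)}$ is bounded in $k$ for $x\in\T$. Then $\phi(x)=x$ on $\T$. We may take $\Theta$ to be the identity, and $\sigma=\gamma$ is isotropic.
\end{proof}

\section{Conclusion}\label{sec:end}

Theorems \ref{thm:main} and \ref{thm:closure} describe the Dirichlet-to-Neumann maps of smooth planar conductivities and identify their limits among admissible operators. We have not treated rough conductivities. Formula \eqref{eq:sumrule} is a form of the nonlinear Plancherel identity. Together with \cite{NRT}, it suggests that the weaker condition $M(\rho)=O(\log\rho)$ should correspond to $\log\det\sigma\in H^1$. For bounded measurable conductivities we have no candidate condition.

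It would also be useful to replace (b) by a lower bound on the minors in \eqref{eq:minors} as $n\to\infty$. Such a bound would involve neither a background nor a Fredholm determinant.

\appendix

\section{A Circularly Positive Operator Outside the Range}\label{app}

We prove the second part of Theorem \ref{thm:closure}. Fix $L>0$ and define
\[
\Lambda e^{in\theta}=|n|\tanh(|n|L)\,e^{in\theta}.
\]
This operator is admissible, and $\Lambda-|D|$ is smoothing. It is the Dirichlet-to-Neumann map of a homogeneous disc with an insulating hole of radius $e^{-L}$. Choose smooth positive functions $\gamma_j$ decreasing to the indicator of $\{|x|\ge e^{-L}\}$. The Dirichlet principle gives $\langle\Lambda_{\gamma_j}f,f\rangle\to\langle\Lambda f,f\rangle$ for real $f$, so $\Lambda$ is circularly positive.

Suppose that $\Lambda=\Lambda_\sigma$, and take $\gamma_0=1$. Rotation invariance and the uniqueness in Proposition \ref{prop:psi} give $\psi(e^{i\vartheta}x,k)=\psi(x,e^{i\vartheta}k)$. By \eqref{eq:phi}, the holomorphic function $\phi$ commutes with rotations, so $\phi(x)=x$. Thus $\Lambda=\Lambda_\gamma$ with $\gamma$ isotropic. The function $\gamma-1$ is flat by Lemma \ref{lem:known}(ii), and $\gamma$ is radial by Nachman's uniqueness theorem \cite{Nac}.

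In the variable $r=-\log|x|$, the potential $W=\gamma^{-1/2}\partial_r^2\gamma^{1/2}$ is integrable on $(0,\infty)$. For $\re z>0$, let $y(r,z)$ be the Jost solution of $-y''+Wy=-z^2y$, asymptotic to $e^{-zr}$. Separation of variables shows that
\[
F(z)=-\frac{y'(0,z)}{z\,y(0,z)}
\]
equals $\tanh(nL)$ at positive integers $z=n$. On a half-plane $\re z\ge C$, the function $F$ is holomorphic and equal to $1+O(1/|z|)$. So $F(z)-\tanh(zL)$ is bounded there and vanishes at the integers, and hence it vanishes identically. This is impossible, because $\tanh(zL)$ is periodic and nonconstant along vertical lines.

\end{document}
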